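# Exact Ramsey numbers of tight cycles, and Lehel's conjecture for hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$ and all sufficiently large $\ell$, we prove that the Ramsey number of the $k$-uniform tight cycle on $\ell$ vertices is exactly $\ell+\ell/\gcd(k,\ell)-1$. This proves, in exact form, a conjecture of Haxell, Łuczak, Peng, Rödl, Ruciński and Skokan. We also prove that every large red/blue coloured complete $k$-graph of order divisible by $k$ can be partitioned into a red and a blue tight cycle. This implies a conjecture of Pfenninger. The proofs also give the exact Ramsey number of long tight paths and, for large hypergraphs, Stein's conjecture on partitions into two tight paths.

## 1. Introduction

The *tight cycle* $C_\ell^{(k)}$ has $\ell$ cyclically ordered vertices, and its edges are the sets of $k$ consecutive vertices. The *tight path* $P_\ell^{(k)}$ is defined in the same way from a linear order. The Ramsey number $r(F)$ of a $k$-graph $F$ is the least $N$ such that every red/blue colouring of $K_N^{(k)}$ contains a monochromatic copy of $F$.

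### Ramsey numbers

The Ramsey numbers of graph paths and cycles are classical (Gerencsér–Gyárfás, Bondy–Erdős, Faudree–Schelp, Rosta). Haxell, Łuczak, Peng, Rödl, Ruciński and Skokan [5] conjectured that
$$r(C_\ell^{(k)})=(1+o(1))\Big(1+\frac1{\gcd(k,\ell)}\Big)\ell,$$
and proved this for $k=3$. Lo and Pfenninger [8] proved it for $k=4$ and $4\mid\ell$. Pfenninger [12] proved it for all $k$ when $k\mid \ell$, and deduced the asymptotics for tight paths. To our knowledge, every case with $k\ge4$ and $k\nmid\ell$ was open, and no exact value for long tight cycles or paths was known for any $k\geq3$.

**Theorem 1.** *For every $k\ge2$ and all sufficiently large $\ell$,*
$$r(C_\ell^{(k)})=\ell+\frac{\ell}{\gcd(k,\ell)}-1\qquad\text{and}\qquad r(P_\ell^{(k)})=\ell+\Big\lfloor\frac \ell k\Big\rfloor-1 .$$

### Partitions

Lehel's conjecture, proved by Bessy and Thomassé [1], says that every red/blue coloured complete graph can be partitioned into a red and a blue cycle. As usual, the empty set and a single edge of the appropriate colour count as cycles and as paths.

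For hypergraphs, a red and a blue tight cycle can disjointly cover all but $o(N)$ vertices. This was proved by Bustamante, Hàn and Stein [2] for $k=3$, by Lo and Pfenninger [7] for $k=4$, and by Pfenninger [12] for all $k$. For $k=3$, Garbe, Mycroft, Lang, Lo and Sanhueza-Matamala reduced the error to $2$ (see [12]). Pfenninger [12] conjectured that a constant error $c_k$ suffices for every $k$. Stein [14] proved that every red/blue coloured complete $3$-graph can be partitioned into a red and a blue tight path, and conjectured the same for all $k$.

**Theorem 2.** *Let $k\ge2$, let $N$ be sufficiently large, and colour $K_N^{(k)}$ red and blue.*

*(a) If $k\mid N$, the vertices can be partitioned into a red and a blue tight cycle.*

*(b) Whatever the residue of $N$, the vertices can be partitioned into a red and a blue tight path.*

Part (a) proves Pfenninger's conjecture with $c_k=k-1$. For $k\ge3$ its divisibility hypothesis cannot be omitted, since there are counterexamples with $N\equiv1\pmod k$ [7, Proposition 1].

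### Method

We follow Łuczak's idea [10] of reducing cycles to connected matchings. The monochromatic tight components form a tree, which is a reformulation of a lemma of Lo and Pfenninger [9]. The cycle lengths available in a component are controlled by a permutation group, the tight connectivity group of Sankar [13].

The main new step is Lemma 4: a component that is not a leaf of the tree either has the full symmetric group or is exactly a family $\{e:|e\cap X|=a\}$. Together with linear programming duality, this gives the required fractional matchings and identifies all near-extremal colourings (Section 3).

Sections 4 and 5 turn fractional matchings into cycles, using sampling and tilings by blow-ups in the spirit of Lang [6]. The use of $(k+1)$-sets containing both colours comes from [12]. Section 6 treats the near-extremal colourings.

### Conventions and standard tools

Fix $k\ge2$. A *colouring of $V$* is a red/blue colouring of the $k$-subsets of $V$. Implicit constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$. Constants in a hierarchy $\alpha\ll\beta\ll1$ are chosen from right to left and may depend on $k$. We write $e-u+z$ for $(e\setminus\{u\})\cup\{z\}$.

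For disjoint sets $X,Y$, *layer $j$* of $(X,Y)$ consists of the $k$-subsets of $X\cup Y$ with exactly $j$ vertices in $X$. A *box* is a product $B_1\times\dots\times B_h$ of disjoint vertex sets of a common size, called its *side*.

Besides Ramsey's theorem and linear programming duality, we use four standard facts.

* **(T1)** If $A\subseteq V^h$ has density $\beta$, then at least $\beta^{2^h}|V|^{2h}$ pairs $x,y\in V^h$ satisfy $\prod_i\{x_i,y_i\}\subseteq A$. This follows from $h$ applications of Cauchy–Schwarz.
* **(T2)** (Erdős [4].) Given $h$, $b$ and $\beta>0$, every subset of density at least $\beta$ in a sufficiently large $h$-dimensional box contains a box of side $b$.
* **(T3)** (Bounded differences [11].) If $f$ depends on $n$ independent variables and changing one of them changes $f$ by at most $c$, then $\mathbb P(|f-\mathbb Ef|\ge t)\le2e^{-t^2/(2c^2n)}$. The same holds if $f$ depends on independent uniform permutations of total length $n$ and a transposition changes $f$ by at most $c$.
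* **(T4)** (Weak regularity, partite form; see [3].) Given $h$ and $\xi>0$, there is $t_0$ with the following property. For every subset $A$ of a sufficiently large $h$-dimensional box there is $t\le t_0$ such that each factor splits into $t$ equal clusters and fewer than $t$ further vertices, with all but $\xi t^h$ products of clusters *regular*. Regular means that the density of $A$ changes by at most $\xi$ when each cluster is replaced by a subset of relative size at least $\xi$.

## 2. The tree of components

Two $h$-sets are *adjacent* if they share $h-1$ vertices. Let $J$ be the adjacency graph on the $k$-subsets of $V$. The *components* of a colouring are the connected components of the subgraphs of $J$ induced by the two colours.

For $w:V\to\mathbb R$ write $w(A)=\sum_{v\in A}w(v)$. Order the vertices by weight, breaking ties arbitrarily.

**(2.1)** *If the family of $h$-sets $A$ with $w(A)<t$ is nonempty, then it is connected and contains the set $A_0$ of the first $h$ vertices.*

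Indeed, exchanging a vertex of $A\setminus A_0$ for one of $A_0\setminus A$ does not increase the weight.

Let $\mathcal T$ be the graph on the components in which two components are joined if they contain adjacent $k$-sets. Joined components have different colours.

**Lemma 3** (cf. [9, Lemma 3.6]). *$\mathcal T$ is a tree.*

*Proof.* We first show that every subgraph $E$ of $J$ with all degrees even is a sum of triangles modulo $2$. Identify $V$ with a set of integers, and let the height of a $k$-set be its sum. Let $e$ be a highest set incident with $E$. Two of its neighbours in $E$ have the form $f=e-a+a'$ and $g=e-b+b'$, with $a'<a$, $b'<b$ and $a'\le b'$.

If $a=b$ or $a'=b'$, add the triangle $efg$ to $E$. Otherwise $h=e-b+a'$ is lower than $e$ and adjacent to $e,f,g$, and we add $efh$ and $ehg$. The degree of $e$ decreases, and all new edges join sets lower than $e$. So repeating this step empties $E$.

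Now let $TT'$ be an edge of $\mathcal T$. A triangle of $J$ that meets both $T$ and $T'$ lies in $T\cup T'$, so it has exactly two edges between them. Hence every closed walk in $J$ has an even number of steps between $T$ and $T'$. A cycle of $\mathcal T$ through $TT'$ would give a closed walk with exactly one such step. Finally, $\mathcal T$ is connected because $J$ is. ∎

The *branches* at a component $T$ are the connected components of $J-T$. There is one for each neighbour of $T$ in $\mathcal T$. An edge $TT'$ of $\mathcal T$ splits the $k$-sets into two *sides*, and every adjacent pair on opposite sides consists of a member of $T$ and a member of $T'$.

A *row* is an ordered $k$-tuple of distinct vertices. It has the colour of its underlying set. A *move* changes one entry of a row so as to give a row of the same colour.

For a $k$-set $e$ with an ordering $x$, let $G_e$ be the set of permutations $\pi$ of $e$ such that moves can turn $x$ into $(\pi x_1,\dots,\pi x_k)$. Moves commute with permutations of coordinates, so $G_e$ does not depend on the ordering and is a group.

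**(2.2)** *If $u\ne v$ and the $k$-sets $e$, $e-u+z$, $e-v+z$ have the same colour, then the transposition $(uv)$ lies in $G_e$.*

To see this, use the moves $(u,v)\to(z,v)\to(z,u)\to(v,u)$.

A component $T$ is *full* if $G_e=\operatorname{Sym}(e)$ for some $e\in T$. For $m\mid k$, it is *$m$-good* if some $G_e$ with $e\in T$ contains a permutation all of whose cycles have length $m$. Full components are $m$-good. By (2.2), a component containing all $k$-subsets of a $(k+1)$-set is full.

**Lemma 4 (Rigidity).** *Suppose that $T$ has degree at least two in $\mathcal T$ and is not full. Then $T$ is layer $a$ of a partition $V=X\cup Y$, where $0<a<k$, $|X|>a$ and $|Y|>k-a$.*

*Proof.* Split $J-T$ into nonempty families $\mathcal A,\mathcal B$ with no adjacency between them.

For $e\in T$, call $u,v\in e$ equivalent if $u=v$ or $(uv)\in G_e$. This is an equivalence relation, and we call its classes *blocks*. There are at least two blocks, because $T$ is not full. For $z\notin e$ put
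$$F_e(z)=\{u\in e:\ e-u+z\in T\}.$$
By (2.2), $F_e(z)$ lies within one block.

The $k$-subsets of a $(k+1)$-set are pairwise adjacent, and they do not all lie in $T$. So every $(k+1)$-set contains members of exactly one of $\mathcal A,\mathcal B$. Call it an $\mathcal A$-set or a $\mathcal B$-set accordingly. For $e\in T$, partition $V\setminus e=A_e\cup B_e$ according to whether $e+z$ is an $\mathcal A$-set or a $\mathcal B$-set. Call $e$ *two-sided* if both parts are nonempty. Some $\mathcal A$-set is adjacent to some $\mathcal B$-set, and their intersection is a two-sided member of $T$.

Let $e$ be two-sided, $z\in A_e$ and $z'\in B_e$. Then $F_e(z)\cup F_e(z')=e$. Otherwise some $u$ would give adjacent sets $e-u+z\in\mathcal A$ and $e-u+z'\in\mathcal B$. Hence $e$ has exactly two blocks, namely $F_e(z)$ and $F_e(z')$. Varying $z$ and $z'$ separately, we can name the blocks $P_e,Q_e$ so that $F_e$ equals $P_e$ throughout $A_e$ and equals $Q_e$ throughout $B_e$. Put $X_e=P_e\cup A_e$ and $Y_e=Q_e\cup B_e$. For $u\in e$ and $z\notin e$ we have shown:

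**(2.3)** *$e-u+z\in T$ if and only if $u$ and $z$ lie in the same part of $(X_e,Y_e)$.*

We claim that every neighbour $e'=e-u+z\in T$ is two-sided and gives the same partition. By symmetry assume $u\in P_e$ and $z\in A_e$.

* Since $e'+u=e+z$, we have $u\in A_{e'}$ and $F_{e'}(u)=P_e-u+z$.
* For $z'\in B_e$, the set $e'+z'$ contains $e-u+z'\in\mathcal B$. So $B_e\subseteq B_{e'}$. Thus $e'$ is two-sided and $P_{e'}=P_e-u+z$.
* For $z''\in A_e-z$ we have $e'-z+z''=e-u+z''\in T$. So $F_{e'}(z'')$ contains $z$ and therefore equals $P_{e'}$. Thus $z''\in A_{e'}$.

Hence $X_{e'}=X_e$, as claimed. Since $T$ is connected, all its members give the same partition $(X,Y)$. By (2.3), $T$ is exactly layer $|P_e|$. The stated inequalities hold because $P_e,Q_e,A_e,B_e$ are nonempty. ∎

A layer as in Lemma 4 has exactly two branches, $\{e:|e\cap X|<a\}$ and $\{e:|e\cap X|>a\}$, by (2.1). Each of its members has a neighbour in both branches. By (2.2), its groups $G_e$ contain $\operatorname{Sym}(e\cap X)\times\operatorname{Sym}(e\cap Y)$. So it is $m$-good whenever $m$ divides both $a$ and $k$.

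## 3. Fractional matchings and extremal colourings

A *type* is a triple $(p,q,\sigma)$. A colouring of an $n$-set is *$\delta$-close* to this type if there are a partition $X\cup Y$ and alternating colours $c_p,\dots,c_q$ such that

* $\big||X|-\sigma n\big|\le\delta n$, and
* at most $\delta n^k$ sets are *wrong*, meaning that they lie in a layer $j\in[p,q]$ and do not have colour $c_j$.

The extremal types for Theorem 1 (with $m\mid k$) and for Theorem 2 are, respectively,
$$\mathcal E_m=\Big\{\Big(p,\,p+m,\,\frac{p+m}{k+m}\Big):\ 0\le p\le k-m,\ m\mid p\Big\},$$
$$\mathcal E_*=\{(a-1,\,a+1,\,a/k):\ 0<a<k\}\cup\{(0,0,0)\}.$$

**Lemma 5.** *Let $h\ge1$ and $1/s,\eta\ll\varepsilon\ll1/h$. Let $w,w'$ be nonnegative functions on an $s$-set, each with average at most $(1+\eta)/(h+1)$. Suppose that every $h$-set $A$ has $w(A)\ge1$ or $w'(A)\ge1$. Then there are positive integers $a,a'$ with $a+a'=h+1$ and disjoint sets $X,Y$ with*
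$$|X|\ge\Big(\frac a{h+1}-\varepsilon\Big)s,\qquad |Y|\ge\Big(\frac{a'}{h+1}-\varepsilon\Big)s,$$
*such that $(w,w')$ is within $\varepsilon$ of $(0,1/a)$ on $X$ and within $\varepsilon$ of $(1/a',0)$ on $Y$.*

*Proof.* We may truncate both functions at $2$. Suppose there are counterexamples with $s\to\infty$ and $\eta\to0$. Along a subsequence, the distribution of $(w,w')$ converges weakly to a probability measure on $[0,2]^2$. Let $\Sigma$ be its support and $c$ its mean, and put $t=1/(h+1)$.

Then $c\le(t,t)$ coordinatewise. Also, every sum of $h$ points of $\Sigma$, with repetition allowed, has a coordinate at least $1$. This holds because every neighbourhood of a point of $\Sigma$ contains the values of unboundedly many vertices.

*Claim. If $u,v\in\Sigma$ and the segment $uv$ contains a point $c'\le(t,t)$, then $c'=(t,t)$ and $\{u,v\}=\{(1/a',0),(0,1/a)\}$ for some positive integers with $a+a'=h+1$.*

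We may assume $v_1\le t$. Then $v_2\ge1/h$, so $u_2\le t$, and so $u_1\ge1/h$. In particular the segment has negative slope. Let $a'\in[1,h]$ be the least integer with $a'u_1+(h-a')v_1\ge1$, and put $a=h+1-a'$. Minimality gives $(a'-1)u_2+av_2\ge1$. Hence
$$t(a'u+av)\ \ge\ t(1+v_1,\,1+u_2)\ \ge\ (t,t)\ \ge\ c'.$$
The first and last points lie on a segment of negative slope, so equality holds throughout. This proves the claim.

Let $c'$ be the last point of $\operatorname{conv}\Sigma$ on the ray from $c$ in direction $(-1,-1)$. A supporting line at $c'$ meets $\operatorname{conv}\Sigma$ in a possibly degenerate segment $uv$ with $u,v\in\Sigma$. By the claim, $c'=c=(t,t)$. The mean thus lies on a supporting line, so $\Sigma$ lies in the segment $uv$.

An interior point of this segment lies on neither axis. If it belonged to $\Sigma$, it would contradict the claim together with $u$ or $v$. So $\Sigma=\{(1/a',0),(0,1/a)\}$, with masses $a't$ and $at$. Hence the conclusion holds far along the subsequence, a contradiction. ∎

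A *fractional matching* assigns nonnegative weights to sets so that each vertex receives total weight at most $1$. Let $\nu^*(T)$ be the largest total weight of a fractional matching in $T$.

**Proposition 6.** *Let $m\mid k$ and $1/s\ll\eta\ll\delta\ll1$. If a colouring of an $s$-set $V$ is not $\delta$-close to any type in $\mathcal E_m$, then some $m$-good component $T$ has $\nu^*(T)>(1+\eta)s/(k+m)$.*

*Proof.* Suppose not, and put $W=(1+\eta)s/(k+m)$. Write "good" for "$m$-good". A full component exists by Ramsey's theorem.

By duality, each good $T$ has a function $w_T\ge0$ with $w_T(V)\le W$ and $w_T(e)\ge1$ for all $e\in T$. By (2.1), the family $L_T=\{e:w_T(e)<1\}$ lies in a single branch $\beta(T)$ at $T$. At least $s-kW=\Omega(s)$ vertices have weight below $1/k$. So $L_T$ contains a monochromatic $K_{k+1}^{(k)}$, and $\beta(T)$ contains a good component.

Choose a good $T$ with $|\beta(T)|$ minimal. Let $T,D_1,\dots,D_h,T'$ be a shortest path in $\mathcal T$ from $T$ to a good component in $\beta(T)$. Every branch at $T'$ that does not contain $T$ is a proper subset of $\beta(T)$. So $\beta(T')$ contains $T$.

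*Case $h=0$.* The families $L_T$ and $L_{T'}$ lie on opposite sides of $TT'$, so they are disjoint. Apply Lemma 5 for $k$-sets to $w=w_T$ and $w'=w_{T'}$, with $\eta\ll\varepsilon\ll\delta$. Its conclusion gives $w_T(V)\ge(1/(k+1)-O(\varepsilon))s$, so $m=1$.

It also shows that layer $a-1$ of $(X,Y)$ lies in $L_{T'}$ and layer $a$ lies in $L_T$. Each member of either layer has a neighbour in the other. Hence layer $a-1$ lies in $T$ and layer $a$ lies in $T'$. The colouring is therefore $\delta$-close to $(a-1,a,a/(k+1))\in\mathcal E_1$, a contradiction.

*Case $h\ge1$.* Lemma 4 applies to each $D_i$. Let $D_1$ be layer $p+1$ of $(X,Y)$, with the parts named so that $T$ lies in its lower branch.

Suppose that $D_i$ is layer $p+i$ and $i<h$. Then the branch at $D_{i+1}$ containing $T$ is $\{e:|e\cap X|\le p+i\}$. By the remarks after Lemma 4, $D_{i+1}$ consists exactly of the sets outside this branch that are adjacent to it. So $D_{i+1}$ is layer $p+i+1$.

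Put $q=p+h+1$. By induction, the $D_i$ are the layers strictly between $p$ and $q$. Therefore layers $p,\dots,q$ are monochromatic with alternating colours. No $D_i$ is good, so no multiple of $m$ lies strictly between $p$ and $q$.

Since $\beta(T)=\{e:|e\cap X|>p\}$, every $k$-set with at least $j=k-p$ vertices in $Y$ has $w_T$-weight at least $1$. We claim that $|Y|\le jW$. If not, choose $Y'\subseteq Y$ with $jW<|Y'|\le jW+1$. Then $|V\setminus Y'|>(k-j)W$. Choose $j$ vertices of $Y'$ and $k-j$ vertices of $V\setminus Y'$ uniformly at random. Each vertex is chosen with probability less than $1/W$. So the expected weight is less than $1$, a contradiction.

Symmetrically, $w_{T'}$ gives $|X|\le qW$. Thus $s\le(k+q-p)W$, which forces $q-p\ge m$. It follows that $q=p+m$ and $m\mid p$. The bounds on $|X|$ and $|Y|$ now give $|X|=qs/(k+m)+O(\eta s)$. Again the colouring is $\delta$-close to a type in $\mathcal E_m$. ∎

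For Theorem 2, put
$$\theta=\frac{k+1}{k}+\frac1{4k^2}.$$
The *value* of a fractional matching of $k$-sets and $(k+1)$-sets is the total weight of its $k$-sets plus $\theta$ times the total weight of its $(k+1)$-sets. The bonus $1/(4k^2)$ will correspond to a capacity to absorb leftover vertices.

For an edge $TT'$ of $\mathcal T$, a $(k+1)$-set is *mixed* if it contains members of both $T$ and $T'$. All its $k$-subsets then lie in $T\cup T'$. Let $\mu(T,T')$ be the largest value of a fractional matching consisting of members of $T\cup T'$ and mixed sets.

**Proposition 7.** *Let $1/s\ll\eta\ll\delta\ll1$. If a colouring of an $s$-set $V$ is not $\delta$-close to any type in $\mathcal E_*$, then some edge $TT'$ of $\mathcal T$ has $\mu(T,T')>(1+\eta)s/k$.*

*Proof.* Suppose not. By duality, each edge $TT'$ has a function $w=w_{TT'}\ge0$ with $w(V)\le(1+\eta)s/k$, under which members of $T\cup T'$ weigh at least $1$ and mixed sets weigh at least $\theta$.

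The $(k+1)$-sets of weight below $\theta$ form a nonempty connected family, and none of them is mixed. So all their $k$-subsets lie on one side of $TT'$. Orient the edge towards that side. By (2.1), the family $L(w)$ of $k$-sets of weight below $1$ lies on that side too: it avoids $T\cup T'$, and if nonempty it is connected and contains the lightest $k$-set.

Let $T$ be a sink of the oriented tree.

*Claim. Let $\eta\ll\alpha\ll1$ and $\alpha'=\alpha/(16k^2)$. If the branch at $T$ containing a neighbour $T'$ has at least $\alpha s$ disjoint members, then at least $\alpha's$ vertices satisfy $w_{TT'}(v)\le1/k-\alpha'$.*

Extend $\lceil\alpha s\rceil$ of these members to disjoint $(k+1)$-sets. By the orientation, each weighs at least $\theta$. Writing $x_+=\max(x,0)$, we get
$$\sum_v\big(1/k-w_{TT'}(v)\big)_+\ \ge\ \frac{\alpha s}{4k^2}-\frac{\eta s}k\ \ge\ 2\alpha's .$$
Each term is at most $1$, and the claim follows.

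The colouring is not $\delta$-close to $(0,0,0)$, so more than $\delta s^k$ sets have the colour opposite to that of $T$. By (T1), some component of this colour has at least $\delta^{2^k}s^k$ rows. It therefore has at least $\delta^{2^k}s/k^2$ disjoint members. Let $T'$ be the neighbour of $T$ whose branch contains this component, and put $w=w_{TT'}$.

By the claim, $L(w)$ has linearly many disjoint members, with a constant depending only on $\delta$ and $k$. It lies in the branch at $T$ of a neighbour $T''\ne T'$. So the claim also applies to $w'=w_{TT''}$. Moreover $L(w')$ lies in a branch at $T$ other than that of $T''$. Thus $L(w)$ and $L(w')$ lie in different branches at $T$.

Replace $w$ by $1/k+\lambda(w-1/k)$, with $\lambda>0$ chosen to make the minimum zero. By the claim, $\lambda$ is bounded in terms of $\delta$ and $k$. The family $L(w)$ is unchanged, and the new average is at most $(1+\lambda\eta)/k$. Rescale $w'$ in the same way.

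Choose $v,v'$ with $w(v)=w'(v')=0$. Every $(k-1)$-set $A$ avoiding $v,v'$ has $w(A)\ge1$ or $w'(A)\ge1$. Otherwise $A+v\in L(w)$ and $A+v'\in L(w')$ would be equal or adjacent.

Apply Lemma 5 on $V\setminus\{v,v'\}$ with $h=k-1$ and $\eta\ll\varepsilon\ll\delta$. Layer $a+1$ of the resulting $(X,Y)$ lies in $L(w)$, and layer $a-1$ lies in $L(w')$. Each member of layer $a$ is then adjacent to two different branches, so it belongs to $T$. Hence layers $a\pm1$ have the other colour. The colouring is $\delta$-close to $(a-1,a+1,a/k)$, a contradiction. ∎

## 4. Sampling

From now on $|V|=N$. The *sample* $S\in V^s$ consists of $s$ independent uniformly random vertices.

**Lemma 8.** *Let $1/N\ll1/s\ll\delta'\ll\delta\ll1$, and fix a type in some $\mathcal E_m$ or in $\mathcal E_*$. Suppose that the colouring of $V$ is not $\delta$-close to it. Then the probability that $S$ has distinct entries and is $\delta'$-close to it is at most $1/s$.*

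*Proof.* Suppose first that $p<q$, and that $(X,Y)$ witnesses that $S$ is $\delta'$-close. Both parts have size $\Omega(s)$. By averaging, some $(k-1)$-set $A$ in $S$ with $|A\cap X|=p$ lies in only $O(\delta's)$ wrong sets. Put
$$X_A=\{v\in V\setminus A:\ A+v\text{ has colour }c_{p+1}\}.$$
Within $S$, this set differs from $X$ in $O(\delta's)$ vertices. So it witnesses that $S$ is $O(\delta')$-close.

Now fix the colours and the indices of $A$, in one of at most $2s^{k-1}$ ways, and condition on the vertices of $A$. The partition $(X_A,V\setminus X_A)$ violates one of the two conditions for $\delta$-closeness. By (T3), its restriction to $S$ violates that condition for $\delta/2$, except with probability $e^{-\Omega(\delta^2s)}$. A union bound finishes this case.

For the type $(0,0,0)$, use the same argument with $\varnothing$ in place of $X_A$. ∎

Two disjoint rows $x,y$ are *linked* if all rows in $\prod_i\{x_i,y_i\}$ have the same colour. Their concatenation is then a monochromatic tight path. Put $K=(k+2)2^{k+1}$.

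**Lemma 9.** *Let $1/N\ll\gamma\ll1/s\ll1$. There are at most $s^K$ disjoint monochromatic sets of rows, called* classes*, with the following properties.*

*(a) Let $x,y$ lie in one class and let $U$ be a set of at most $\gamma N$ vertices. There are pairwise disjoint rows $z_1,\dots,z_t$ avoiding $U$, with $0\le t\le1/\gamma$, such that consecutive rows of $x,z_1,\dots,z_t,y$ are linked.*

*(b) With probability at least $3/4$ the sample is* coherent*: its entries are distinct, each row within it belongs to a class, and moves within it preserve the class.*

*Proof.* Put $n=N^k$ and $\varepsilon=s^{-K}$, and consider the graph of linked pairs. Start with all rows in one part. Whenever a part can be split into sets $A,B$ with fewer than $\varepsilon|A||B|$ edges between them, split it. The classes are the final parts of size at least $\varepsilon n$. They are connected, hence monochromatic.

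Call an ordered linked pair *lost* if it is not inside a class. At most $\varepsilon n^2$ lost pairs join different parts, and at most $\varepsilon n^2$ lie inside small parts.

(a) Let $C$ be the class. Put $\zeta=\varepsilon^2/2$ and $\zeta'=\varepsilon\zeta^2/4$. Since $C$ cannot be split, every row of $C$ has at least $\zeta n$ neighbours in $C$. Let $A_1$ be the neighbourhood of $x$ in $C$. Form $A_{j+1}$ by adding to $A_j$ all rows of $C$ with at least $\zeta'n$ neighbours in $A_j$.

Suppose $y\notin A_{j+1}$. Then $|C\setminus A_j|\ge\zeta n/2$, so at least $2\zeta'n^2$ edges join $A_j$ to $C\setminus A_j$. At most $\zeta'n^2$ of them end outside $A_{j+1}$. Hence $|A_{j+1}\setminus A_j|\ge\zeta'n$.

It follows that $y\in A_j$ for some $j\le2+1/\zeta'$. Walk back from $y$ to $A_1$, decreasing the index at each step. Each step has at least $\zeta'n$ choices, and only $O(\gamma n)$ rows meet $U$ or a row already chosen.

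(b) Fix a colour and a coordinate $i$. Encode a move $x\to x'$ of this colour in coordinate $i$ by the $(k+1)$-tuple $(x,x_i')$. Let $\beta$ be the density in $V^{k+1}$ of such tuples for which $x,x'$ are not in a common class.

If $(x,x'_i)$ and $(y,y'_i)$ span a box of side $2$ of such tuples, then $y$ is linked to both $x$ and $x'$. So $(x,y)$ or $(x',y)$ is lost. By (T1), $\beta^{2^{k+1}}\le4\varepsilon+O(1/N)$. Likewise, the rows of a given colour that lie in no class have density $\beta'$ with $(\beta')^{2^k}\le2\varepsilon+O(1/N)$. Both densities are $O(s^{-k-2})$, and a union bound proves (b). ∎

Let $\mathcal C$ consist of one class, or of two classes of different colours.

A *plain box* is a $k$-dimensional box contained in a class of $\mathcal C$. Its *value* is its side. The *faces* of a $(k+1)$-dimensional box are obtained by omitting one factor. Such a box is *mixed* if each face, with its factors suitably ordered, is a plain box, and both colours occur among the faces. Its *value* is $\theta$ times its side.

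For $S\in V^s$, call a $k$-set of indices *usable* if its entries can be ordered to form a row in a class of $\mathcal C$. Call a $(k+1)$-set of indices *usable* if all its $k$-subsets are usable and both colours occur among them. Let $f_{\mathcal C}(S)$ be the largest value of a fractional matching of usable sets.

Moves can take any row of a component to some ordering of any other member of that component. So if $S$ is coherent and a row of a component $T$ of $S$ lies in a class of $\mathcal C$, then every member of $T$ is usable.

**Lemma 10.** *Let $1/N\ll1/b\ll1/s\ll\xi\ll1$ and $0<\lambda\le1$. If $\mathbb P(f_{\mathcal C}(S)\ge\lambda s)\ge s^{-3K}$, then there are vertex-disjoint plain and mixed boxes, each of side at least $b$, with total value at least $(\lambda-O(\xi))N$.*

*Proof.* Changing one entry changes $f_{\mathcal C}$ by at most $\theta<2$. By (T3), the hypothesis forces $\mathbb Ef_{\mathcal C}\ge(\lambda-\xi/2)s$. By (T3) again, the set $\mathcal G=\{S:f_{\mathcal C}(S)\ge(\lambda-\xi)s\}$ has density at least $1-\xi/2$. By averaging, it has density at least $1-\xi$ in some $s$-dimensional box of side $\lfloor N/s\rfloor$.

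Apply (T4) in this box. All but an $O(\xi)$ fraction of the products of clusters are regular with density at least $1/2$. Group the clusters at random into $t$ vertex-disjoint products. In some outcome, all but $O(\xi t)$ of these products are regular with density at least $1/2$.

The *pattern* of $S$ records, for each $k$-tuple of indices, which class (if any) contains the corresponding entries. The number of patterns is bounded in terms of $s$. In each of the regular dense products, use (T2) repeatedly to remove a box of side $b^2$ that lies in $\mathcal G$ and has constant pattern. Regularity lets us continue until less than a $\xi$ fraction of the vertices remains. In total these boxes cover $(1-O(\xi))N$ vertices.

For each such box, take an optimal fractional matching $(x_e)$ for its pattern. For every usable $e$, cut out a box of side $\lfloor x_eb^2\rfloor$ from the factors indexed by $e$. These smaller boxes can be chosen vertex-disjoint, and each is plain or mixed once its factors are suitably ordered. Discard those of side less than $b$. The rest have total value at least $(\lambda-\xi)sb^2-2^{s+1}b$. Summing over the $s$-dimensional boxes proves the lemma. ∎

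## 5. Non-extremal colourings

In this section
$$1/N\ll1/b\ll\gamma\ll1/s\ll\xi\ll\eta\ll\delta'\ll\delta\ll1,$$
and we fix the classes given by Lemma 9.

A *slot* in a plain box is a tight path formed by two disjoint rows of the box. Any two disjoint rows of a plain box are linked. So unused rows of the box can be inserted between the two rows of a slot.

**Proposition 11.** *Let $m\mid k$, and suppose that the colouring is not $\delta$-close to any type in $\mathcal E_m$. Then it contains a monochromatic $C^{(k)}_\ell$ whenever*
$$\frac{k}{\gcd(k,\ell)}=m\qquad\text{and}\qquad \frac N3\le\ell\le\Big(1+\frac\eta4\Big)\frac{kN}{k+m}.$$

*Proof.* Let $i\in[0,k-1]$ be the residue of $\ell$ modulo $k$. Put $\rho x=(x_{i+1},\dots,x_k,x_1,\dots,x_i)$. All cycles of this rotation have length $m$. So every $m$-good component has a row $x$ that moves can turn into $\rho x$.

By Lemmas 8 and 9, with probability at least $1/2$ the sample is coherent and not $\delta'$-close to any type in $\mathcal E_m$. Apply Proposition 6 to each such sample. By averaging, there is a class $C$ for which, with probability at least $s^{-K}/2$, both of the following hold:

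* $f_{\{C\}}(S)\ge(1+\eta)s/(k+m)$;
* $S$ contains a row $x$ with $x,\rho x\in C$.

By Lemma 10, $C$ contains at most $N/b$ vertex-disjoint boxes, each of side at least $b$, with total side at least $(1+\eta/2)N/(k+m)$.

The rows $x$ with $x,\rho x\in C$ have density at least $s^{-K-k}/2$. By (T1), they include a box $\prod_j\{x_j,y_j\}$ of side $2$. Then
$$P=x_1\dots x_k\,y_1\dots y_i$$
is a tight path in the colour of $C$. Its first $k$ vertices form the row $x\in C$. Its last $k$ vertices form the row $\rho(y_1,\dots,y_i,x_{i+1},\dots,x_k)\in C$.

Choose a slot in each box, avoiding $P$. Use Lemma 9(a) repeatedly to join $P$ and all the slots into one monochromatic tight cycle. This uses $O(N/(b\gamma))\le\gamma N$ vertices, and the length is congruent to $\ell$ modulo $k$.

Delete the used vertices from the boxes, and trim the factors of each box to equal size. The total side falls by at most $\gamma N$. Now insert rows into the slots, one at a time, until the length is $\ell$. ∎

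**Proposition 12.** *If the colouring is not $\delta$-close to any type in $\mathcal E_*$, then it satisfies the conclusions of Theorem 2.*

*Proof.* By Lemmas 8 and 9 and Proposition 7, there is a pair $\mathcal C$ of classes of different colours with
$$\mathbb P\big(f_{\mathcal C}(S)\ge(1+\eta)s/k\big)\ge s^{-2K}/2.$$
Lemma 10 gives at most $N/b$ vertex-disjoint boxes with total value at least $(1+\eta/2)N/k$. This exceeds $N/k$, so some box is mixed.

*The skeleton.* Choose pairwise disjoint slots, one in each plain box and one in each face of each mixed box. If $k\mid N$, use Lemma 9(a) to join the slots of each colour into a tight cycle. Otherwise join the slots of each colour into a tight path. In that case, also extend the red path by the first $i$ entries of an unused row from the box or face of its last slot, where $i$ is the residue of $N$ modulo $k$.

This skeleton has at most $\gamma N$ vertices, and the number of other vertices is divisible by $k$. We insert all of them into slots.

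Delete the skeleton vertices from the boxes and trim the factors to equal size. Reduce the side of each mixed box to a multiple of $4k^2$. Discard mixed boxes whose side is below a large constant depending on $k$. These steps lose value $O(\gamma N)$, so the total value is still at least $N/k$.

Let $Z$ be the set of vertices outside the skeleton and the boxes. Then $k$ divides $|Z|$. For a plain box, $k$ times its value equals its number of vertices. For a mixed box of side $t$, $k$ times its value exceeds its number of vertices by $t/(4k)$. Hence $|Z|\le\sum t/(4k)$, where the sum is over the mixed boxes. Each summand is a multiple of $k$. So we can distribute $Z$ among the mixed boxes so that a box of side $t$ receives $u\le t/(4k)$ vertices, with $k\mid u$.

*Absorption.* Consider one mixed box, with factors $B_1,\dots,B_{k+1}$. Number them so that the faces omitting $B_k$ and $B_{k+1}$ have different colours. Treat the vertices $z$ assigned to the box in turn.

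By (T2), the unused part of $B_1\times\dots\times B_{k-1}$ contains a box $Q$ of side $3$ whose tuples all form sets of one colour with $z$. Say this is the colour of the face on $B_1,\dots,B_k$; the other case is symmetric. Take three disjoint unused rows of this face whose entries in $B_1,\dots,B_{k-1}$ come from $Q$. Replace the $B_k$-entry of the middle row by $z$.

The three rows now form a monochromatic tight path, because each edge through $z$ consists of $z$ and a tuple of $Q$. This path begins and ends with rows of the face, so we insert it into the slot of that face. Each step uses at most three vertices of each factor. So more than half of every factor stays unused, which justifies the use of (T2).

Afterwards let $t_j\le t$ vertices remain in $B_j$. Then
$$\sum_j t_j=(k+1)t-(3k-1)u=kt^*$$
for an integer $t^*\ge t$. For each $j$, take $t^*-t_j$ rows from the face omitting $B_j$. This requires $\sum_{j\ne i}(t^*-t_j)=t_i$ vertices of $B_i$. So the rows can be chosen to partition the remaining vertices. Insert them into the corresponding slots.

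Finally, partition each plain box into rows and insert them into its slot. All vertices are now covered. When $k\mid N$, the two cycles also contain the required paths. ∎

## 6. Extremal colourings

We call the vertices of a path or cycle that is to be embedded its *positions*.

**Lemma 13.** *Let $0<\varepsilon<1$. Positions are to be filled, one at a time, with vertices of $V$. A* constraint *consists of a nonempty set $A$ of at most $k$ positions and fewer than $\varepsilon^kN^{|A|}$ forbidden maps $A\to V$. Suppose that each position belongs to at most $k$ constraints. Then all forbidden maps can be avoided by excluding, at each step, at most $k\varepsilon N$ vertices determined by the previous choices.*

*Proof.* Maintain the property that a constraint with $t$ unfilled positions has fewer than $(\varepsilon N)^t$ forbidden completions. When one of its positions is filled, fewer than $\varepsilon N$ choices destroy this property. At the end, each constraint has fewer than one forbidden completion. ∎

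A *$j$-labelling* of a tight path or cycle labels its positions by $\mathsf X$ and $\mathsf Y$ so that each edge has exactly $j$ labels $\mathsf X$. Positions $k$ steps apart then have equal labels.

**Lemma 14.** *Let $1/N\ll\delta\ll\alpha\le1$, and let $X,Y\subseteq V$ be disjoint. Let $H$ be a subfamily of layer $j$ that misses at most $\delta N^k$ members of that layer. Suppose that every vertex of $X\cup Y$ lies in at least $\alpha N^{k-1}$ members of $H$. Let $F$ be a $j$-labelled tight path or cycle with at least $N/3$ positions, at most $|X|$ of them labelled $\mathsf X$ and at most $|Y|$ labelled $\mathsf Y$. Then $H$ contains $F$.*

*Proof.* We take a uniformly random label-respecting injection $\phi$ of the positions into $X\cup Y$, and then repair it.

Say that a vertex $v$ *fits* position $i$ if the label of $i$ matches the part containing $v$, and $\phi(e-i)+v\in H$ for every edge $e\ni i$ of $F$.

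Fix $v\in X\cup Y$. There are $\Omega(N)$ positions $i$ with the right label that lie in $k$ edges. For such an $i$, the members of $H$ through $v$ give at least $\alpha N^{k-1}$ tuples that respect the labels of $i+1,\dots,i+k-1$. For each $1\le t<k$, the positions $i+t$ and $i+t-k$ have the same label, and every edge through $i$ contains exactly one of them. By (T1), $v$ therefore fits $i$ with probability at least $\alpha^{2^{k-1}}-O(1/N)$.

Generate $\phi$ from random orderings of $X$ and $Y$. A transposition changes the number of positions that $v$ fits by at most $4k$. By (T3), with probability $1-o(1)$ every vertex fits at least $\beta N$ positions, where $\beta=\beta(\alpha,k)>0$.

Call an edge $e$ of $F$ *unsafe* if, for some $A\subseteq e$, at least $\sqrt\delta N^{|A|}$ ways of refilling $A$ turn $\phi(e)$ into a missing member of the layer. Taking $A=\varnothing$ shows that safe edges are mapped into $H$.

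The restriction of $\phi$ to $e$ is uniform on $\Omega(N^k)$ maps. So the expected number of such refillings of $A$ is $O(\delta N^{|A|})$. By Markov's inequality, $e$ is unsafe with probability $O(\sqrt\delta)$. Fix $\phi$ so that every vertex fits at least $\beta N$ positions and the union $D$ of the unsafe edges has size $O(\sqrt\delta N)$.

We refill $D$ using Lemma 13 with $\varepsilon^k=\sqrt\delta$. Each edge $e$ meeting $D$ gives a constraint on $e\cap D$, which forbids the missing members of the layer. The required bound holds because $e$ is either safe or contained in $D$.

For each $i\in D$ in turn, choose a position $i'$ such that

* $\phi(i)$ fits $i'$;
* $i'$ has distance at least $k$ from $D$ and from all previously chosen positions;
* $\phi(i')$ is not excluded at $i$.

There are at least $\beta N-O(\sqrt\delta N)-k\varepsilon N>0$ choices. Swap the vertices at $i$ and $i'$.

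The final map is a label-respecting injection. Edges meeting $D$ are mapped into $H$ by Lemma 13. Every other edge is either safe and unchanged, or is changed at exactly one position, to a vertex that fits it. ∎

For the rest of this section let $1/N\ll\delta\ll\alpha\ll1$. Suppose that the colouring is $\delta$-close to an extremal type $(p,q,\sigma)$, as witnessed by $(X,Y)$ and $c_p,\dots,c_q$.

A vertex is *typical* if it lies in at most $\sqrt\delta N^{k-1}$ wrong sets. All but $O(\sqrt\delta N)$ vertices are typical. The *$t$-link* of $v$ consists of the $k$-sets $e\ni v$ with $|(e-v)\cap X|=t$. For $j\in[p,q]$, we call $v$

* an *$X_j$-vertex* if at least $\alpha N^{k-1}$ sets in its $(j-1)$-link have colour $c_j$;
* a *$Y_j$-vertex* if at least $\alpha N^{k-1}$ sets in its $j$-link have colour $c_j$.

Typical vertices of $X$ are $X_j$-vertices when $j>0$. Typical vertices of $Y$ are $Y_j$-vertices when $j<k$.

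**(6.1)** *Let $X^*$ be a set of $X_j$-vertices and $Y^*$ a disjoint set of $Y_j$-vertices, differing from $X$ and $Y$ respectively in $O(\sqrt\delta N)$ vertices. (If $j=0$ take $X^*=\varnothing$ instead, and if $j=k$ take $Y^*=\varnothing$.) Then Lemma 14 applies to the sets of colour $c_j$ in layer $j$ of $(X^*,Y^*)$.*

Indeed, this family misses $O(\sqrt\delta N^k)$ members of the layer, and all degrees are at least $\alpha N^{k-1}/2$.

**Proposition 15.** *There is a monochromatic copy of $F$ in each of the following situations.*

*(i) $F=C_\ell^{(k)}$, $d=\gcd(k,\ell)$, $N=\ell+\ell/d-1$, and the type lies in $\mathcal E_m$ with $m=k/d$.*

*(ii) $F=P_\ell^{(k)}$, $N=\ell+\lfloor\ell/k\rfloor-1$, and the type lies in $\mathcal E_m$ with $m=1$.*

*Proof.* In both situations $q=p+m$ and
$$|X|=q\ell/k+O(\delta N),\qquad |Y|=(k-p)\ell/k+O(\delta N).\tag{6.2}$$

*Case 1: every vertex is an $X_q$-vertex or a $Y_p$-vertex.* Partition $V$ into a set $X^*$ of $X_q$-vertices and a set $Y^*$ of $Y_p$-vertices, keeping typical vertices in their original parts.

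We claim that $F$ has a $q$-labelling with $x$ labels $\mathsf X$ and a $p$-labelling with $y$ labels $\mathsf Y$, where $x+y\le N+1$.

In (i), use labellings of period $d$ with $q/m$ and $p/m$ labels $\mathsf X$ per period, respectively. Then $x+y=(q+k-p)\ell/k=N+1$.

In (ii), write $\ell=kn+i$ with $0\le i<k$. Repeat the words $\mathsf Y^{k-q}\mathsf X^q$ and $\mathsf X^p\mathsf Y^{k-p}$, respectively. Since $q=p+1$,
$$x+y=(k+1)n+(i-k+p+1)_++(i-p)_+\le(k+1)n+i=N+1.$$

Thus $|X^*|\ge x$ or $|Y^*|\ge y$. These cases are symmetric, so assume the latter. The $p$-labelling has $p\ell/k+O(1)$ labels $\mathsf X$. By (6.2), $X$ has more typical vertices than this. Apply (6.1) with $j=p$ to $Y^*$ and the typical vertices of $X$.

*Case 2: some vertex $z$ is neither an $X_q$-vertex nor a $Y_p$-vertex.* Choose random sets $X'\subseteq X-z$ and $Y'\subseteq Y-z$ of a large size depending only on $k$. With probability $1-O(\alpha)-O(\sqrt\delta)>0$, both of the following hold.

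1. Within $X'\cup Y'\cup\{z\}$, no set in the $p$-link of $z$ has colour $c_p$, and no set in its $(q-1)$-link has colour $c_q$.
2. Every $A\subseteq X'\cup Y'$ with $|A|<k$ lies in at most $\sqrt\delta N^{k-|A|}$ wrong sets.

By the product version of Ramsey's theorem, we may shrink $X'$ and $Y'$ to size $2k$ so that, for each $t$, the $t$-link of $z$ within these sets has a single colour $\chi_t$.

By property 1, $\chi_p\ne c_p$ and $\chi_{q-1}=c_{q-1}$. Let $j\ge p$ be least with $\chi_j=c_j$. Then
$$p<j<q\qquad\text{and}\qquad\chi_{j-1}=\chi_j=c_j .$$
In particular $m\geq 2$, so $F$ is a cycle. We embed it in layer $j$, using $z$ to correct the residue of its length.

Number the positions $0,\dots,\ell-1$ and put $z$ at position $0$. Let $g(t)=\lfloor tj/k\rfloor$. Label a position $t\ge1$ by $\mathsf X$ if $g(t+1)>g(t)$, and by $\mathsf Y$ otherwise. Every edge avoiding $0$ has $j$ labels $\mathsf X$.

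An edge through $0$ consists of the positions $0,\dots,a$ and $\ell+a+1-k,\dots,\ell-1$, for some $0\le a<k$. Since $g(1)=0$, its number of labels $\mathsf X$ is
$$j+g(a+1)+g(\ell)-g(\ell+a+1)\in\{j-1,j\}.$$
Fill the $k-1$ positions on each side of $0$ with distinct vertices of $X'$ and $Y'$, respecting the labels. All edges through $0$ now have colour $c_j$.

Every other edge still has an unfilled position. By property 2, Lemma 13 lets us avoid all wrong sets, with $\varepsilon^k=O(\sqrt\delta)$. By (6.2) and $p<j<q$, both $X$ and $Y$ have $\Omega(N)$ more vertices than the labelling needs. So at every step there is an unused vertex in the correct part that is not excluded. The resulting cycle has colour $c_j$. ∎

**Proposition 16.** *If the type lies in $\mathcal E_*$, then the colouring satisfies the conclusions of Theorem 2.*

*Proof.* Suppose first that the type is $(0,0,0)$, with $c_0$ blue. Let $Z$ be the set of vertices that are not $Y_0$-vertices, so $|Z|=O(\sqrt\delta N)$.

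Take a tight cycle with $k|Z|$ positions, and put the vertices of $Z$ at every $k$th position. Each edge contains one vertex of $Z$, and the $0$-link of that vertex has fewer than $\alpha N^{k-1}$ blue sets. By Lemma 13 with $\varepsilon^k=O(\alpha)$, we can fill the other positions with distinct typical vertices of $Y$ so that the cycle is red. By (6.1), the remaining vertices span a blue tight cycle.

Now let the type be $(a-1,a+1,a/k)$, with $c_a$ blue. Let $Z$ be the set of vertices that are neither $X_a$-vertices nor $Y_a$-vertices. Partition $V\setminus Z$ into a set $X^*$ of $X_a$-vertices and a set $Y^*$ of $Y_a$-vertices, keeping typical vertices in their original parts. Write $N=kn+i$ with $0\le i<k$, and put
$$D=|X^*|-an-\min(i,a),\qquad \Delta=2D+|Z|.$$
Both $|D|$ and $|Z|$ are $O(\sqrt\delta N)$. We build a short red cycle that covers $Z$ and removes the imbalance $D$.

Choose a cyclic word of length $O(\sqrt\delta N)$ with $|Z|$ letters $\mathsf Z$, $x$ letters $\mathsf X$ and $y$ letters $\mathsf Y$, where $x-y=\Delta$. We require that no two letters $\mathsf Z$ are adjacent and that no $\mathsf X$ is adjacent to a $\mathsf Y$. Such a word exists:

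* If $|Z|\le1$, take $\mathsf X^{\Delta}\mathsf Z^{|Z|}$ or $\mathsf Y^{-\Delta}\mathsf Z^{|Z|}$, according to the sign of $\Delta$. Note that $\Delta\ne0$ when $|Z|=1$.
* If $|Z|\ge2$, take $\mathsf X^u\mathsf Z\mathsf Y^y\mathsf Z(\mathsf X\mathsf Z)^{|Z|-2}$ with suitable $u,y\ge1$.

The word has even length, say $2r$, and $x=r+D$. After every second letter insert $\mathsf X^{a-1}\mathsf Y^{k-a-1}$. This gives a labelled tight cycle with $kr$ positions, of which $ar+D$ are labelled $\mathsf X$.

Each edge consists of two consecutive original letters, $a-1$ inserted letters $\mathsf X$ and $k-a-1$ inserted letters $\mathsf Y$. So an edge either has no $\mathsf Z$ and $a\pm1$ letters $\mathsf X$, or has one $\mathsf Z$ and $a-1$ or $a$ letters $\mathsf X$.

Put the vertices of $Z$ at the positions labelled $\mathsf Z$. Layers $a\pm1$ contain at most $\delta N^k$ blue sets. For $z\in Z$, the $(a-1)$-link and the $a$-link each contain fewer than $\alpha N^{k-1}$ blue sets. By Lemma 13 with $\varepsilon^k=O(\alpha)$, we can fill the other positions with distinct typical vertices of $X$ and $Y$, respecting the labels, so that the cycle is red.

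There remain $k(n-r)+i$ vertices. Exactly $a(n-r)+\min(i,a)$ of them lie in $X^*$, and the others lie in $Y^*$. These numbers match the $a$-labelling of a tight path obtained by repeating $\mathsf X^a\mathsf Y^{k-a}$. If $i=0$, this is also an $a$-labelling of a tight cycle. By (6.1), the remaining vertices span a blue tight path, and a blue tight cycle if $k\mid N$. ∎

## 7. Proofs of the theorems

Fix $\delta$ small enough for Sections 5 and 6.

**Proof of Theorem 2.** Apply Proposition 16 if the colouring is $\delta$-close to a type in $\mathcal E_*$, and Proposition 12 otherwise. ∎

**Proof of Theorem 1.** Put $d=\gcd(k,\ell)$ and $m=k/d$.

*Upper bounds.* If $N=\ell+\ell/d-1$, then $\ell=k(N+1)/(k+m)$. So Proposition 11 or Proposition 15(i) gives a monochromatic $C_\ell^{(k)}$.

Now let $N=\ell+\lfloor\ell/k\rfloor-1$. Either Proposition 15(ii) gives a monochromatic $P_\ell^{(k)}$, or Proposition 11 with $m=1$ gives a monochromatic tight cycle on $k\lceil\ell/k\rceil$ vertices. Such a cycle contains $P_\ell^{(k)}$.

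*Lower bounds.* We use the standard constructions (see [5, 8]). For cycles, take $|X|=\ell/d-1$ and $|Y|=\ell-1$, and colour $e$ by the parity of $|e\cap X|$. Along a monochromatic $C_\ell^{(k)}$ the number $|e\cap X|$ is constant. So membership in $X$ has period $k$ around the cycle, and hence period $d$. The cycle therefore lies inside $Y$ or uses at least $\ell/d$ vertices of $X$. Both are impossible.

For paths, take $|X|=\lfloor\ell/k\rfloor-1$ and $|Y|=\ell-1$. Colour the $k$-subsets of $Y$ red and all other $k$-sets blue. A red $P_\ell^{(k)}$ does not fit in $Y$. A blue one would contain $\lfloor\ell/k\rfloor$ disjoint edges, each meeting $X$. ∎

## References

1. S. Bessy and S. Thomassé, Partitioning a graph into a cycle and an anticycle, a proof of Lehel's conjecture, *J. Combin. Theory Ser. B* 100 (2010).
2. S. Bustamante, H. Hàn and M. Stein, Almost partitioning 2-coloured complete 3-uniform hypergraphs into two monochromatic tight or loose cycles, arXiv:1701.07806.
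3. F. R. K. Chung, Regularity lemmas for hypergraphs and quasi-randomness, *Random Structures Algorithms* 2 (1991).
4. P. Erdős, On extremal problems of graphs and generalized graphs, *Israel J. Math.* 2 (1964).
5. P. Haxell, T. Łuczak, Y. Peng, V. Rödl, A. Ruciński and J. Skokan, The Ramsey number for 3-uniform tight hypergraph cycles, *Combin. Probab. Comput.* 18 (2009).
6. R. Lang, Tiling dense hypergraphs, arXiv:2308.12281.
7. A. Lo and V. Pfenninger, Towards Lehel's conjecture for 4-uniform tight cycles, arXiv:2012.08875.
8. A. Lo and V. Pfenninger, The Ramsey number for 4-uniform tight cycles, arXiv:2111.05276.
9. A. Lo and V. Pfenninger, Almost partitioning every 2-edge-coloured complete $k$-graph into $k$ monochromatic tight cycles, *Innov. Graph Theory* 1 (2024), 1–19.
10. T. Łuczak, $R(C_n,C_n,C_n)\le(4+o(1))n$, *J. Combin. Theory Ser. B* 75 (1999).
11. C. McDiarmid, On the method of bounded differences, in *Surveys in Combinatorics*, Cambridge University Press, 1989.
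12. V. Pfenninger, On $k$-uniform tight cycles: the Ramsey number for $C_{kn}^{(k)}$ and an approximate Lehel's conjecture, arXiv:2406.14468.
13. M. Sankar, The Turán density of 4-uniform tight cycles, *Advances in Combinatorics* 2026:4; arXiv:2411.01782.
14. M. Stein, Monochromatic paths in 2-edge-coloured graphs and hypergraphs, *Electron. J. Combin.* 30 (2023), P1.53.
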